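\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cc}{\mathbf c}
\newcommand{\RR}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jp}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp pointwise Weyl laws for singular metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pointwise Weyl law on closed $n$-dimensional manifolds when the metric itself is singular. First, we bound the error term for every continuous metric by its moduli of smoothness, and show that the bound is optimal in every class $C^{0,\omega}$ and $C^{1,\omega}$. In particular, the classical error term $O(\la^{n-1})$ of Avakumovi\'c, Levitan and H\"ormander holds for all $C^{1,\omega}$ metrics if and only if $\omega(t)\log(1/t)$ is bounded. It fails for some $C^1$ metrics, and the optimal error for Lipschitz metrics is $\la^{n-1}\log\la$. Second, we prove the error term $O(\la^{n-1})$ for $-\Delta_g+V$ when $V$ and the second derivatives of $g$ belong to weak $L^n$. The exponent $n$ is optimal. This extends the theorem of Huang and Zhang on $L^n$ potentials to the principal part of the operator. The proofs use an induction on time scales in place of a parametrix for the wave equation.
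\end{abstract}
\maketitle

In this paper we determine how much regularity of the metric is needed for the \emph{pointwise} Weyl law, and what the error term becomes when there is less. Let $M$ be a smooth closed connected manifold of dimension $n\ge2$, let $g$ be a continuous Riemannian metric, and let $\rho>0$ be a continuous weight. We denote by $H$ the self-adjoint operator on $L^2(M,\rho\,dv_g)$ with quadratic form $\int|\nabla u|_g^2\,\rho\,dv_g$. The main case is $\rho=1$, where $H=-\Delta_g$. The weight will allow us to include potentials.

Let $\la_j^2$ be the eigenvalues of $H$ and let $e_j$ be an orthonormal basis of eigenfunctions. These are continuous, so we may define
\[
e(x,\la)=\rho(x)\sum_{\la_j\le\la}|e_j(x)|^2,\qquad \RR(x,\la)=e(x,\la)-c_n\la^n,
\]
where $(2\pi)^nc_n$ is the volume of the unit ball in $\R^n$. We write $e_V$ and $\RR_V$ for the corresponding functions of $H_V=-\Delta_g+V$ on $L^2(M,dv_g)$, with $V$ real-valued. For smooth coefficients, the sharp pointwise Weyl law of Avakumovi\'c \cite{Av}, Levitan \cite{Le} and H\"ormander \cite{Ho} states that
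\begin{equation}\label{sharp}
\sup_{x\in M}|\RR(x,\la)|=O(\la^{n-1}).
\end{equation}
The round sphere shows that this cannot be improved.

Singular potentials on smooth manifolds have been studied in several recent works. Huang-Sogge \cite{HS} proved the sharp Weyl law for the counting function when $V$ is in the Kato class. Frank-Sabin \cite{FS} obtained pointwise results in three dimensions. Huang-Zhang \cite{HZ} then proved in all dimensions that $\RR_V=o(\la^n)$ for Kato potentials and that $\RR_V=O(\la^{n-1})$ for $V\in L^n$. These results are sharp by \cite{HZ2}. The proofs treat $V$ as a perturbation of an operator with smooth coefficients. A singular metric cannot be treated in this way, and below $C^{1,1}$ its geodesics need not even be unique.

For singular metrics, the sharp law for the counting function was proved by Zielinski \cite{Zi}, Ivrii \cite{Iv} and Bronstein-Ivrii \cite{BI}, the last under a logarithmic modulus of continuity for $\nabla g$. See also Mikkelsen \cite{Mik}. This method places $H$ between two mollified operators and uses the min-max principle, which does not compare spectral functions at a point. Smith \cite{Sm1}, \cite{Sm2} and Koch-Smith-Tataru \cite{KST} proved sharp upper bounds for the increments $e(x,\la+1)-e(x,\la)$. These are $O(\la^{n-1})$ for Lipschitz metrics and $O(\la^{n-s})$ for $C^s$ metrics, $0<s<1$. For operators on $\R^n$ with $C^s$ coefficients, Miyazaki \cite{Miy} obtained the pointwise error $O(\la^{n-s'})$ for $s'<s$. To our knowledge, the regularity threshold for \eqref{sharp} has not been determined before.

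Fix a finite atlas. For $k=1,2$, let $\Omega_k(t)$ be the supremum of the $k$-th differences of $g_{ij}$ and $\rho$ with steps of length at most $t$.

\begin{theorem}\label{T1}
Let $g$ and $\rho$ be continuous, and put $\kappa=\la^{-1}+\Omega_1(\la^{-1})$. Then for $\la\ge1$
\[
\sup_{x\in M}|\RR(x,\la)|\le C\la^n\big(\kappa+\Omega_2(\la^{-1})\log(2+\kappa^{-1})\big).
\]
\end{theorem}

This is an analogue of Lebesgue's inequality for the partial sums of a Fourier series \cite{Zy}. If $\omega$ is a concave modulus of continuity, it gives for $\la\ge2$
\[
|\RR(x,\la)|\ls\begin{cases}
\la^{n-s}\log\la,& g\in C^s,\ 0<s<1,\\
\la^{n-1}\log\la,& g\text{ Lipschitz},\\
\la^{n-1}\big(1+\omega(\la^{-1})\log\la\big),& g\in C^{1,\omega}.
\end{cases}
\]
The logarithm disappears on the Besov scale with a finite integrability exponent.

\begin{theorem}\label{T2}
Let $0<\sigma\le1$ and $1\le q<\infty$. If $g$ and $\rho$ belong to $B^{\sigma+n/q}_{q,\infty}$, then for $\la\ge1$
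\[
\sup_{x\in M}|\RR(x,\la)|\le C\la^{n-\sigma}.
\]
\end{theorem}

\begin{theorem}\label{T3}
Let $n/2<p\le n$. Suppose that $V$ and the second derivatives of $g$ belong to the weak space $L^{p,\infty}$. Then for $\la\ge1$
\[
\sup_{x\in M}|\RR_V(x,\la)|\le C\la^{n-2+n/p}.
\]
If moreover $p>\max(n-1,4/3)$, then $e_V(x,\la+1)-e_V(x,\la)\le C\la^{n-1}$ for all $x$.
\end{theorem}

So the sharp law holds for $W^{2,n}$ metrics, which have curvature in $L^n$ and need not be Lipschitz. For smooth $g$, the case $p=n$ contains the $L^n$ theorem of \cite{HZ}. It also covers the Coulomb potential $|x|^{-1}$, which is not in $L^n$. The last assertion gives H\"ormander's eigenfunction bound $O(\la^{(n-1)/2})$ for a still larger class of metrics.

The constants depend only on $n$, on the exponents, and on the sizes of the charts and the bounds for the coefficients in them. By Anderson \cite{An}, a manifold with $|\mathrm{Ric}|\le K$ and injectivity radius at least $i_0$ has harmonic charts of uniform size with uniform $C^{1,\alpha}$ bounds. Hence the constant in \eqref{sharp} for $-\Delta_g$ depends only on $n$, $K$ and $i_0$. Compare Donnelly's eigenfunction estimate \cite{Do} under sectional curvature bounds.

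Our last theorem shows that the error terms in Theorems \ref{T1} and \ref{T3} are sharp.

\begin{theorem}\label{T4}
In each of the following cases there is a conformally flat metric $g$ on $\mathbb T^n$, smooth away from the origin, such that $-\Delta_g$ has the stated property.

{\rm(a)} Let $\omega\not\equiv0$ be a concave modulus of continuity, $j\in\{0,1\}$, and $\kappa(\la)=\la^{-j}\omega(\la^{-1})$. If $j=1$, assume that $\omega(t)\log(1/t)$ is unbounded as $t\to0$. Then $g\in C^{j,\omega}$ and
\[
\limsup_{\la\to\infty}\frac{\RR(0,\la)}{\la^n\kappa(\la)\log(1/\kappa(\la))}>0.
\]

{\rm(b)} Let $n/2<p<n$. Then $g\in W^{2,p}$, and $\RR(0,\la)$ is not $O(\la^{n-2+n/p-\delta})$ for any $\delta>0$.
\end{theorem}

In particular, \emph{the sharp law \eqref{sharp} holds for all $C^{1,\omega}$ metrics if and only if $\omega(t)\log(1/t)$ is bounded.} It fails for some $C^1$ metrics, although their spectral clusters satisfy the same $L^\infty$ bound as in the smooth case.

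Our strategy is to rescale the wavelength to one and decompose the spectral function according to dyadic times $R$. The term at time $R$ measures how much of a wave emitted at $x$ has returned to $x$. For small $R$ we compute it by first order perturbation theory, which leads to divided differences as in \cite{HS}, \cite{HZ}. For large $R$ the phase of the wave is unknown, and we prove only that the wave leaves the ball of radius $R$. This is a positive commutator estimate in the spirit of the minimal velocity bounds of scattering theory \cite{HSS}. The key point is that $\nabla g$ enters its main error term to a power greater than one. The estimate is applied to spectral clusters of width $1/R$, and an induction on $R$ supplies the cluster bounds that it requires. The examples use the oscillation at twice the wave number which goes back to von Neumann-Wigner \cite{vNW}.

We do not treat manifolds with boundary, or improvements of \eqref{sharp} under assumptions on the geodesics.

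Section 1 derives Theorems \ref{T1}--\ref{T3} from Lemmas \ref{long}--\ref{ground}. The two main lemmas are proved in Sections 2 and 3, and Theorem \ref{T4} in Section 4. The Appendix contains the other two. We write $A\ls B$ for $A\le CB$ with $C$ independent of $\la$, $x$ and the scale parameters, and $A\approx B$ for $A\ls B\ls A$. Also $\jp s=(1+|s|^2)^{1/2}$, $D=-i\nabla$, and $\|\cdot\|$ is the $L^2$ norm. The letters $r$ and $R$, with or without indices, denote powers of two, which are at least one unless stated otherwise.

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

Fix $x_0\in M$. After an affine change of coordinates and multiplication of $\rho$ by a constant, we have $x_0=0$, $g(0)=I$ and $\rho(0)=1$. These changes do not affect $e(x_0,\la)$. In coordinates, $H=-m^{-1}\dv(a\nabla)$ with $m=\rho\sqrt{\det g}$ and $a=mg^{-1}$.

We compare $H$ with operators on $L^2(\R^n,m\,dx)$ of the form
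\begin{equation}\label{model}
L=m^{-1}A,\quad A=-\dv(a\nabla),\quad \cc=(a-I,m-1),\quad \cc(0)=0,\quad \|\cc\|_\infty\le\eps_0.
\end{equation}
Here $\cc$ is real and continuous, $a$ is symmetric, and $\eps_0=\eps_0(n)$ is small. We call $L$ a \emph{model of radius $d$} if its coefficients at $\la x$ equal those of $H$ at $x$ for $|x|<d$. In this section the model is obtained by multiplying $(a-I,m-1)$ by a smooth cutoff with small support and then dilating by $\la$. Its radius is independent of $x_0$ and $\la$.

Two standard facts hold for $L$, even with measurable coefficients. The heat kernel is continuous and has Gaussian upper bounds \cite{Da}, and $\cos t\sqrt L$ propagates with speed at most $2$ \cite{Si}. Kernels are taken with respect to $m\,dx$.

A \emph{source of radius $r$} is a function $f$ with $\|f\|\le1$ supported in a ball of radius $r$. We also regard $\delta_y$ as a source of radius one, with $F(L)\delta_y=F(L)(\cdot,y)$. Let $\mu_f$ be the spectral measure of $L$ associated with $f$, and let $\mu=\mu_{\delta_0}$. The heat kernel bound gives
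\begin{equation}\label{rough}
\mu_f([0,\tau])\ls\tau^{n/2},\qquad\tau\ge1.
\end{equation}
We measure spectral clusters by
\[
\Lambda(R)=1+\sup\Big\{\frac{R'}{r}\,\mu_f\big([1-\tfrac1{R'},1+\tfrac1{R'}]\big):\ R'\le R,\ r\ge1,\ f\text{ a source of radius }r\Big\}.
\]
Note that $\Lambda(1)\ls1$ and $\Lambda(2R)\le2\Lambda(R)$.

Next we quantify the regularity of $\cc$. Fix $2<q\le\infty$. Let $\|F\|_{q,r}$ be the $\ell^q$ norm of the sequence $\sup_Q|F|$, where $Q$ runs over the dyadic cubes of side $r$. Suppose that
\begin{equation}\label{hyp}
\begin{gathered}
\cc=\cc_0+\cc_1,\qquad \operatorname{supp}\hat\cc_0\subset\{|\xi|\le1/2\},\qquad \|\nabla^2\cc_0\|_{q,1}+\|\cc_1\|_{q,1}\le E,\\
\nabla\cc_0=\sum_rd_r,\qquad\|d_r\|_{q,r}\le\kappa_r,
\end{gathered}
\end{equation}
where the sum is finite. Put $\gamma=1-2/q>0$ and
\begin{gather*}
\eps_1(R)=R\sum_r\kappa_r\min(1,r/R)^{1/q},\qquad\eps_2(R)=ER^{1-1/q},\\
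\alpha(R)=R^{-1}\eps_1(R)+\eps_1(R)^{1+\gamma}+\eps_2(R).
\end{gather*}

Finally, fix an even real $\zeta\in C_0^\infty((-8,8))$ equal to one on $[-4,4]$, with inverse Fourier transform $\check\zeta$. Let
\[
h(s)=\int_s^\infty\check\zeta(s')\,ds',\qquad h_R(\tau)=h(R(\tau-1)).
\]
Thus $h_R$ is the indicator function of $(-\infty,1]$ smoothed at scale $1/R$.

The next two lemmas carry the proof. Their constants depend only on $n$ and $q$.

\begin{lemma}[Long times]\label{long}
There is $\delta_*>0$ such that if
\begin{equation}\label{small}
\sum_{R\le R_0}\alpha(R)\le\delta_*,
\end{equation}
then $\Lambda(R_0)\ls1$, and for $R_1\le R_0$
\[
\Big|\mu([0,1])-\int h_{R_1}d\mu\Big|\ls R_0^{-1}+R_1^{-8}+\sum_{R_1\le R\le R_0}\frac{\alpha(R)}R.
\]
\end{lemma}

\begin{lemma}[Short times]\label{short}
For $R\ge2$ there is a linear functional $\ell_R$ such that
\[
\Big|\int h_R\,d\mu-c_n-\ell_R(\cc)\Big|\ls R^{-8}+R^6\Big(E+\sum_r\kappa_r\Big)^2.
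\]
Moreover, $|\ell_R(\cc)|\ls E$ if $q<\infty$, and $|\ell_R(\cc)|\ls E\log R$ if $q=\infty$.
\end{lemma}

We also need two standard reductions.

\begin{lemma}[Localization]\label{local}
If $L$ is a model of radius $d\ge1/\la$, then for every $R_0$
\[
|e(x_0,\la)-\la^n\mu([0,1])|+e(x_0,\la+d^{-1})-e(x_0,\la)\ls\la^n\Lambda(R_0)\Big(\frac1{R_0}+\frac1{d\la}\Big).
\]
\end{lemma}

\begin{lemma}[Ground state transform]\label{ground}
Under the assumptions of Theorem \ref{T3}, there are a number $E_0$ and a continuous weight $\rho>0$ with $\nabla^2\rho\in L^{p,\infty}$ such that $e_V(x,\la)=e(x,\sqrt{\la^2-E_0})$ for large $\la$.
\end{lemma}

We take the four lemmas for granted in this section. If \eqref{small} holds and $2\le R_1\le R_0$, the first three give
\begin{multline}\label{master}
|\la^{-n}\RR(x_0,\la)-\ell_{R_1}(\cc)|\\
\ls\frac1{d\la}+\frac1{R_0}+\frac1{R_1^8}+R_1^6\Big(E+\sum_r\kappa_r\Big)^2+\sum_{R_1\le R\le R_0}\frac{\alpha(R)}R.
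\end{multline}
We may assume that $\la$ is large. Let $\varphi$ be an even real Schwartz function such that $\hat\varphi$ is supported in $\{|\xi|\le1/2\}$ and equals one near zero. We take $\cc_0=\cc*\varphi$.

\medskip
\noindent\textbf{1. Continuous metrics.}
Take $q=\infty$, and let $\kappa$ be as in Theorem \ref{T1}. The first differences of $\cc$ with step $y$ are $O(\kappa\jp y)$. The second differences are $O((\Omega_2(\la^{-1})+\kappa^2)\jp y^2)$, where $\kappa^2$ accounts for the cutoff and for the passage from $(g,\rho)$ to $(a,m)$. The kernels $\varphi$ and $\nabla^2\varphi$ are even, and $\nabla\varphi$ and $\nabla^2\varphi$ have integral zero. So \eqref{hyp} holds with a single term $d_1$ and
\[
\kappa_1\ls\kappa,\qquad E\ls\Omega_2(\la^{-1})+\kappa^2\ls\kappa.
\]
Hence $\alpha(R)\ls\kappa+\kappa^2R^2+ER$, and \eqref{small} holds with $R_0$ a small fixed multiple of $\kappa^{-1}$, up to a factor of two. Take $R_1\approx\kappa^{-1/8}$. Then $\ell_{R_1}(\cc)$ and the right side of \eqref{master} are $O(\kappa+E\log(1/\kappa))$. This proves Theorem \ref{T1}.

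\medskip
\noindent\textbf{2. Besov metrics.}
By the Besov embedding we may increase $q$, so we assume that
\begin{equation}\label{qq}
q>2,\qquad\sigma+n/q<2.
\end{equation}
The space $B^{\sigma+n/q}_{q,\infty}$ is stable under products and smooth compositions, so it contains the undilated coefficients of the model. Let $\varphi_r=r^{-n}\varphi(\cdot/r)$, and consider the Littlewood-Paley pieces $\cc^r=\cc*(\varphi_r-\varphi_{2r})$ for all dyadic $0<r\le\la$. For the largest such $r$ we take $\cc^r=\cc*\varphi_r$ instead. Then $\|\cc^r\|_{L^q}\ls r^{n/q}(r/\la)^\sigma$, and Bernstein's inequality on cubes gives
\[
\|\nabla^j\cc^r\|_{q,r}\ls\kappa r^{\sigma-j},\qquad\kappa:=\la^{-\sigma}.
\]
We have $\cc_0=\sum_{r\ge1}\cc^r$, $\cc_1=\sum_{r<1}\cc^r$ and $\|F\|_{q,1}\le\max(1,r^{n/q})\|F\|_{q,r}$. By \eqref{qq}, it follows that \eqref{hyp} holds with
\begin{equation}\label{besov}
E\ls\kappa,\qquad\kappa_r\ls\kappa r^{\sigma-1},\quad1\le r\le\la.
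\end{equation}

Let $R\le\kappa^{-1}$. Then $\eps_1(R)\ls\kappa R$ if $\sigma<1$, and $\eps_1(R)\ls\kappa R\log(2/(\kappa R))$ if $\sigma=1$. In both cases
\[
\alpha(R)\ls\kappa\log\la+(\kappa R)^{1+\gamma/2}+\kappa R^{1-1/q}.
\]
So we may again take $R_0\approx\kappa^{-1}$ and $R_1\approx\kappa^{-1/8}$. This time the sum in \eqref{master} consists of three geometric series and is $O(\kappa)$. The other terms and $\ell_{R_1}(\cc)$ are also $O(\kappa)$. This proves Theorem \ref{T2}.

\medskip
\noindent\textbf{3. Potentials.}
By Lemma \ref{ground}, it suffices to prove Theorem \ref{T3} for $H$ when $\nabla^2g,\nabla^2\rho\in L^{p,\infty}$. Put $\sigma=2-n/p$. Bernstein's inequality gives $g,\rho\in B^{\sigma+n/q}_{q,\infty}$ for all $q>p$. So the first assertion follows from Theorem \ref{T2}, and it implies the second when $p=n$.

Let $\max(n-1,4/3)<p<n$, so that $\sigma<1$. If $q$ is slightly larger than $\max(p,2)$, then \eqref{qq} holds and $\sigma+1/q>1$. Now \eqref{besov} gives $\eps_1(R)+\eps_2(R)\ls(R/\la)^\sigma$. Hence \eqref{small} holds with $R_0\approx\la$. Since we may assume $d\le1$, Lemmas \ref{long} and \ref{local} give the second assertion.

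\section{Proof of Lemma \ref{long}}

We begin with the estimate which says that a wave leaves the ball where it starts.

\begin{lemma}[Local decay]\label{decay}
Assume that $\alpha(R)\le1$, and let $B$ be a ball of radius $R$. Let $u$ belong to the spectral subspace of $L$ for $[1/2,3/2]$, with
\[
\|\jp{R(L-1)}^9u\|\le1,\qquad\|u\|_{L^2(\R^n\setminus B)}\le R^{-8}.
\]
Then for $4R\le|t|\le16R$
\[
\|e^{-itL}u\|_{L^2(B)}\ls\Lambda(R)\big(R^{-8}+\alpha(R)\big).
\]
\end{lemma}

\begin{proof}
By complex conjugation we may assume $t>0$. We omit the argument $R$ from $\Lambda,\eps_1,\eps_2,\alpha$. Let $U=e^{-itL}u$ and $U_k=(R(L-1))^kU$ for $0\le k\le8$.

\medskip
\noindent\textbf{1. Commutators.}
Call a function $W$ \emph{diffuse} if $\|W\|\ls1$ and $\|W\|_{L^2(Q)}^2\ls\Lambda r/R$ for every cube $Q$ of side $r\ge1$. This property is preserved by translations, by multiplication by bounded functions, and by convolution with Schwartz functions. For a source $f$ of radius $r$, a dyadic decomposition gives
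\begin{equation}\label{tail}
\int_{1/2}^{3/2}\jp{R(\tau-1)}^{-2}d\mu_f(\tau)\ls\Lambda r/R.
\end{equation}
By the Cauchy-Schwarz inequality and duality, $U_k$ and $LU_k$ are therefore diffuse, uniformly in $t$. So is $\nabla U_k$, by Caccioppoli's inequality.

H\"older's inequality for the sum over the cubes of side $r$ gives
\[
\|FW\|\le\|F\|_{q,r}\,\|W\|^\gamma\sup_Q\|W\|_{L^2(Q)}^{2/q}.
\]
Thus for diffuse $W$
\begin{equation}\label{holder}
\|(\nabla\cc_0)W\|\ls\Lambda^{1/q}R^{-1}\eps_1\|W\|^\gamma,\qquad\|FW\|\ls(\Lambda/R)^{1/q}\|F\|_{q,1}.
\end{equation}
By \eqref{hyp} and Taylor's formula, $\|\cc-\cc(\cdot-y)-y\cdot\nabla\cc_0\|_{q,1}\ls E\jp y^2$. For $\psi\in C_0^\infty(\R^n)$ and diffuse $W$, we obtain
\begin{equation}\label{comm}
\begin{aligned}
{}[\cc,\psi(D)]W&=\int\check\psi(y)\big(\cc-\cc(\cdot-y)\big)W(\cdot-y)\,dy\\
&=i\nabla\cc_0\cdot(\nabla\psi)(D)W+O_{L^2}\big(\Lambda^{1/q}R^{-1}\eps_2\big).
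\end{aligned}
\end{equation}
Since $A=mL$, we also have the identity
\begin{equation}\label{eqn}
\begin{gathered}
m\psi(D)LU_k=A\psi(D)U_k+\dv F_1+F_0,\\
F_1=[a,\psi(D)]\nabla U_k,\qquad F_0=[m,\psi(D)]LU_k.
\end{gathered}
\end{equation}

\medskip
\noindent\textbf{2. Frequencies near the unit sphere.}
Choose $\beta>0$ on $\R$ with $\beta(s)\approx\jp s^{-9}$ and $\operatorname{supp}\hat\beta\subset[-1/20,1/20]$. For instance, one can convolve $\jp s^{-9}$ with a nonnegative Schwartz function with this Fourier support. Let $x_B$ be the center of $B$, fix a unit vector $v$, and put
\[
s(t,x)=(x-x_B)\cdot v-t+2R,\qquad b(t,x)=\int_{s(t,x)}^\infty\beta(s')^2\,ds'.
\]
Then $b\approx\jp{\max(s,0)}^{-17}$ and $|\nabla b|\ls b$. Also $b(t,x)\ls\jp{x-y}^{17}b(t,y)$, so convolution with a Schwartz function is bounded on $L^2(b\,dx)$, uniformly in $t$ and $R$. Define
\[
Y(\psi)=\sup_{0\le t\le16R}\|b^{1/2}\psi(D)U\|\ls1.
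\]

Suppose that $\psi$ is supported in $\{|\xi-v|\le1/5\}$, and that $\tilde\psi\in C_0^\infty$ equals one on its support. Let $w=\psi(D)U$ and $z=\beta(s(t,x))w$. By \eqref{eqn} with $k=0$, we have $im\partial_tw=Aw+\dv F_1+F_0$. Hence
\[
\frac d{dt}\int bm|w|^2=\int m|z|^2-2\im\int\bar z\,v\cdot a\nabla z+2\im\int\big(F_0\,b\bar w-F_1\cdot\nabla(b\bar w)\big).
\]
The function $\hat z$ is supported in $\{|\xi-v|\le1/4\}$. So the first two terms add up to at most
\[
\Big(1+\eps_0-\frac32+\frac52\eps_0\Big)\int|z|^2dx\le0.
\]
Since $\nabla w$ is the convolution of $w$ with a Schwartz function, the last term is bounded by a constant times $(\|b^{1/2}F_0\|+\|b^{1/2}F_1\|)\|b^{1/2}w\|$.

We estimate $F_0$ and $F_1$ by \eqref{comm}, writing $LU=U+R^{-1}U_1$ in $F_0$. The functions $b^{1/2}(\nabla\psi)(D)U$ and $b^{1/2}(\nabla\psi)(D)\nabla U$ are diffuse, and their norms are $O(Y(\tilde\psi))$. So \eqref{holder} gives
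\[
\|b^{1/2}F_0\|+\|b^{1/2}F_1\|\ls\Lambda^{1/q}R^{-1}\big(\eps_1Y(\tilde\psi)^\gamma+R^{-1}\eps_1+\eps_2\big).
\]
At $t=0$ we have $s\ge R$ on $B$, and therefore $\|b^{1/2}w\|\ls\|b^{1/2}u\|\ls R^{-8}$. Integration in $t$ yields
\begin{equation}\label{iterate}
Y(\psi)\ls R^{-8}+\Lambda^{1/q}\big(\eps_1Y(\tilde\psi)^\gamma+R^{-1}\eps_1+\eps_2\big).
\end{equation}

Now let $\psi$ be supported in $\{|\xi-v|\le1/6\}$. We can then choose $\tilde\psi$ so that \eqref{iterate} applies to it too, which gives $Y(\tilde\psi)\ls\Lambda^{1/q}(R^{-8}+\eps_1+\eps_2)$. We substitute this into \eqref{iterate} and use $XZ^\gamma\le X^{1+\gamma}+Z^{1+\gamma}$. The result is $Y(\psi)\ls\Lambda(R^{-8}+\alpha)$. If $t\ge4R$, then $b\approx1$ on $B$. Thus
\begin{equation}\label{near}
\|\psi(D)U\|_{L^2(B)}\ls\Lambda(R^{-8}+\alpha),\qquad4R\le t\le16R.
\end{equation}

\medskip
\noindent\textbf{3. Frequencies away from the unit sphere.}
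Let $\Psi$ be a finite sum of such functions $\psi$, for various $v$, with $\Psi=1$ on $\{||\xi|-1|\le1/10\}$. Put $w_k=(1-\Psi(D))U_k$. Then $\|w_k\|_{H^1}\ls\|(\Delta+1)w_k\|_{H^{-1}}$ with an absolute constant. Since $\eps_0$ is small, we may replace $\Delta+1$ by $A-m$ here. By \eqref{eqn} with $\psi=\Psi$,
\[
(A-m)w_k=R^{-1}mw_{k+1}+\dv F_1+F_0,\qquad0\le k\le7.
\]
Now \eqref{holder} and \eqref{comm} give
\[
\|w_k\|\ls R^{-1}\|w_{k+1}\|+\Lambda^{1/q}R^{-1}(\eps_1+\eps_2).
\]
Since $\|w_8\|\ls1$, we get $\|w_0\|\ls R^{-8}+\Lambda\alpha$. Together with \eqref{near}, this proves the lemma.
\end{proof}

Next we apply Lemma \ref{decay} to the spectral measure of a source. From now on, $\theta\in C_0^\infty((1/2,3/2))$ is a fixed real function equal to one near $1$.

\begin{lemma}\label{return}
Let $\Phi$ range over a bounded subset of $\mathcal S(\R)$, with $\hat\Phi$ supported in $\{4\le|t|\le16\}$. If $\alpha(R)\le1$ and $f$ is a source of radius $r\le R/2$, then
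\[
\Big|\int\Phi(R(\tau-1))\,d\mu_f(\tau)\Big|\ls\frac rR\,\Lambda(R)^2\big(R^{-8}+\alpha(R)\big).
\]
\end{lemma}

\begin{proof}
By \eqref{rough}, inserting the factor $\theta(\tau)^2$ changes the integral by $O(R^{-9})$. Let $\chi_0$ be an even real Schwartz function with $\chi_0(s)=1+O(s^{10})$ near zero and with Fourier support in $[-1/100,1/100]$. By the Paley-Wiener theorem, $\chi_1=s^{-10}(1-\chi_0)$ has Fourier support in the same interval. Both functions are $O(\jp s^{-10})$, and $(\chi_0+s^{10}\chi_1)^2=1$. For $i,j\in\{0,1\}$ put
\[
u_i=\theta(L)\chi_i(R(L-1))f,\qquad\Phi_{ij}(s)=s^{10(i+j)}\Phi(s).
\]
Then
\begin{equation}\label{factor}
\int\Phi(R(\tau-1))\theta(\tau)^2d\mu_f=\frac1{2\pi}\sum_{i,j}\int_{4\le|t|\le16}\hat\Phi_{ij}(t)\big\langle e^{itR(L-1)}u_i,u_j\big\rangle\,dt.
\end{equation}
By \eqref{tail}, we have $\|\jp{R(L-1)}^9u_i\|^2\ls\Lambda(R)r/R$.

Let $B$ be the ball of radius $R$ concentric with the ball that supports $f$. We claim that $\|u_i\|_{L^2(\R^n\setminus B)}=O(R^{-N})$ for all $N$. The function $u_i$ is a bounded superposition of the functions $F(\sqrt L)f$, where
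\[
F(s)=\theta(s^2)e^{itRs^2},\qquad|t|\le1/100.
\]
By nonstationary phase, $\hat F(t')$ and its derivatives are $O(|t'|^{-N})$ for $|t'|\ge R/8$. So $F$ is the sum of an even function with Fourier support in $(-R/4,R/4)$ and a function which is $O(R^{-N}\jp s^{-N})$. The first contributes nothing outside $B$, by finite propagation speed. The second is controlled by \eqref{rough}, and the claim follows.

Lemma \ref{decay} therefore applies to $u_i$ divided by a constant multiple of $(\Lambda(R)r/R)^{1/2}$. Using it in \eqref{factor}, together with the claim for $u_j$, we obtain the stated bound.
\end{proof}

We can now prove Lemma \ref{long}. Fix a Schwartz function $F\ge0$ with $F\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat F\subset[-1,1]$. Let $K$ be a large power of two, let $f$ be a source of radius $r$, and put $R_*=\max(K,2r)$. For $R_*\le R\le R_0$, we decompose the Fourier transform $\hat F(t/R)$ of $RF(R\,\cdot)$ by the partition of unity
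\[
1=\zeta(t/R_*)+\sum_{R'\ge R_*}\big(\zeta(t/(2R'))-\zeta(t/R')\big).
\]
This gives
\[
RF(Rs)=R_*\Phi_*(R_*s)+\sum_{R_*\le R'\le R}R'\Phi_{R'}(R's),
\]
where all the functions $\Phi$ lie in a fixed bounded subset of $\mathcal S(\R)$, and $\hat\Phi_{R'}$ is supported in $\{4\le|t|\le16\}$. Put $s=\tau-1$ and integrate against $\mu_f$. By \eqref{rough}, \eqref{small} and Lemma \ref{return},
\[
R\,\mu_f\big([1-\tfrac1R,1+\tfrac1R]\big)\ls Kr+r\Lambda(R)^2(K^{-8}+\delta_*).
\]
This also holds for $R<R_*$, by \eqref{rough}. Thus there is $C_1\ge\Lambda(1)$, depending only on $n$ and $q$, such that
\begin{equation}\label{boot}
\Lambda(R)\le C_1K+C_1\Lambda(R)^2(K^{-8}+\delta_*),\qquad R\le R_0.
\end{equation}
Choose $K$ and then $\delta_*\le1$ so that $16C_1^2K(K^{-8}+\delta_*)\le1$. If $\Lambda(R/2)\le2C_1K$, then $\Lambda(R)\le4C_1K$, and \eqref{boot} improves this to $\Lambda(R)\le2C_1K$. By induction, $\Lambda(R_0)\ls1$.

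The difference between $h_{R_0}$ and the indicator function of $(-\infty,1]$ is $O(\jp{R_0(\tau-1)}^{-N})$ for all $N$. So the bound on $\Lambda(R_0)$ and \eqref{rough} give
\[
\Big|\mu([0,1])-\int h_{R_0}d\mu\Big|\ls R_0^{-1}.
\]
Moreover $h_{2R}-h_R=\Phi(R(\tau-1))$, where $\Phi(s)=h(2s)-h(s)$ satisfies the assumptions of Lemma \ref{return}. Hence
\[
\Big|\int(h_{2R}-h_R)\,d\mu\Big|\ls R^{-1}\big(R^{-8}+\alpha(R)\big),
\]
the case $R=1$ being a consequence of \eqref{rough}. Summation over $R_1\le R<R_0$ completes the proof.

\section{Proof of Lemma \ref{short}}

Fix a real $\theta_1\in C_0^\infty((-1/2,1))$ with $\theta_1=1-\theta$ on $[0,1]$, and let $k=\theta h_R+\theta_1$. On $[0,\infty)$ we have $k-h_R=O(R^{-N}\jp\tau^{-N})$ for all $N$. So we may replace $\int h_R\,d\mu$ by $k(L)(0,0)$. Since $\zeta=1$ near zero, the difference between $h$ and the indicator function of $(-\infty,0]$ has vanishing moments of all orders. Therefore
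\[
k(-\Delta)(0,0)=(2\pi)^{-n}\int k(|\xi|^2)\,d\xi=c_n+O(R^{-8}).
\]

We use the Helffer-Sj\"ostrand formula \cite{DS}
\[
k(L)=\frac1\pi\int\bar\partial\tilde k(z)(L-z)^{-1}\,d\tau dy,\qquad z=\tau+iy.
\]
Let $w(\tau)=(R^{-2}+(\tau-1)^2)^{1/2}$, so that $|k^{(j)}|\ls w^{-j}$. We take
\[
\tilde k(z)=\chi(y/w(\tau))\sum_{j\le N}k^{(j)}(\tau)\frac{(iy)^j}{j!},
\]
where $N=N(n)$ is large and $\chi\in C_0^\infty((-1/2,1/2))$ equals one near zero. Then $\tilde k$ is supported in $\{|z|\le2\}$, and $|\bar\partial\tilde k|\ls|y|^Nw^{-N-1}$. Hence for $0\le\nu\le N$
\begin{equation}\label{HS}
\int|\bar\partial\tilde k|\,|y|^{-\nu}d\tau dy\ls\int_{-1/2}^{3/2}w^{-\nu}d\tau\ls
\begin{cases}1,&\nu<1,\\ \log R,&\nu=1,\\ R^{\nu-1},&\nu>1.\end{cases}
\end{equation}

\medskip
\noindent\textbf{1. The quadratic error.}
Let $\cc'$ equal $\cc$ on $\{|x|\le R^2\}$ and zero elsewhere. Since $\cc(0)=0$,
\begin{equation}\label{delta}
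\delta:=\|\cc'\|_\infty\ls E+R^2\sum_r\kappa_r.
\end{equation}
For $0\le s\le1$, let $L_s=m_s^{-1}A_s$ be the operator defined by $s\cc'$, and let $J(s)=k(L_s)(0,0)$. The Fourier transform of the even function $u\mapsto k(u^2)$ and its derivatives are $O((R/|t|)^j)$ for every $j$. By finite propagation speed, the times $|t|\le R^2/4$ contribute equally to $k(L)(0,0)$ and $J(1)$. So \eqref{rough} gives $k(L)(0,0)=J(1)+O(R^{-8})$.

Consider $T_s=(A_s+m_s)^{-1}$. For any fixed finite set of exponents $p\in(1,\infty)$, and $\eps_0$ small enough, the Neumann series around $(1-\Delta)^{-1}$ shows that $T_s$ maps $W^{-1,p}$ to $W^{1,p}$. Its $j$-th derivative in $s$ has norm $O(\delta^j)$. The Dirac mass $\delta_0$ belongs to $W^{-1,p}$ for $p<n/(n-1)$. By repeated use of the Sobolev embedding,
\[
f_s=(T_sm_s)^nT_s\delta_0\in L^2,\qquad\|\partial_s^jf_s\|\ls\delta^j,\quad j\le2.
\]
Since $f_s=(1+L_s)^{-n-1}(\cdot,0)$, we have
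\[
J(s)=\frac1\pi\int\bar\partial\tilde k(z)(1+z)^{2n+2}\Big(\int m_sf_s\,(A_s-zm_s)^{-1}(m_sf_s)\,dx\Big)d\tau dy.
\]
The operator $(A_s-zm_s)^{-1}:H^{-1}\to H^1$ has norm $O(|y|^{-1})$. By the resolvent identity, its $j$-th derivative in $s$ has norm $O(\delta^j|y|^{-j-1})$. So \eqref{HS} gives $|J''|\ls\delta^2R^2$, and we conclude that
\begin{equation}\label{taylor}
\int h_R\,d\mu=c_n+J'(0)+O(R^{-8}+\delta^2R^2).
\end{equation}

\medskip
\noindent\textbf{2. The linear term.}
Let $G_z$ be the convolution kernel of $(-\Delta-z)^{-1}$. We split $G_z=G_z^\flat+G_z^\sharp$, where $G_z^\flat$ is obtained by a smooth radial frequency cutoff of compact support which equals one on $\{|\xi|\le2\}$. Then $G_z^\sharp$ is holomorphic in $z$ near the support of $\tilde k$. On that support, $G_z^\sharp$ is bounded in $W^{1,1}$ and decays rapidly with its gradient as $|x|\to\infty$. Integration in polar coordinates gives
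\begin{equation}\label{green}
\|G_z^\flat\|_{H^1}^2\ls|y|^{-1},\qquad\|G_z^\flat\|_{W^{1,\infty}}\ls\log(2+|y|^{-1}).
\end{equation}
For a bounded pair $F=(F_a,F_m)$, with $F_a$ a symmetric matrix, define
\begin{gather}
Q_z(u,v)=\int\big(zF_muv-F_a\nabla u\cdot\nabla v\big)dx,\notag\\
\ell_R(F)=\frac1\pi\int\bar\partial\tilde k(z)\big(Q_z(G_z^\flat,G_z^\flat)+2Q_z(G_z^\flat,G_z^\sharp)\big)d\tau dy.\label{ell}
\end{gather}

We claim that $J'(0)=\ell_R(\cc')$. Replace $\delta_0$ in the definition of $f_s$ by an even smooth approximate identity $\phi$. Then $J(s)$ becomes $\pi^{-1}\int\bar\partial\tilde k\int\phi\,(A_s-zm_s)^{-1}\phi$. Its derivative at zero is $\pi^{-1}\int\bar\partial\tilde k\,Q_z(G_z*\phi,G_z*\phi)$, with $F=\cc'$. The term with two factors $G_z^\sharp*\phi$ is holomorphic in $z$, so it integrates to zero. The claim follows on letting $\phi\to\delta_0$ in $W^{-1,p}$.

Integration by parts in $\xi$ gives $|G_z^\flat|+|\nabla G_z^\flat|\ls|y|^{-1}\jp{|y||x|}^{-j}$ for all $j$. With $j=2n+9$ and \eqref{HS}, this shows that $\ell_R(\cc-\cc')=O(R^{-8})$. So \eqref{delta} and \eqref{taylor} prove the first assertion of the lemma.

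\medskip
\noindent\textbf{3. Estimate of $\ell_R(\cc_1)$.}
By \eqref{green} and H\"older's inequality,
\begin{align*}
|Q_z(G_z^\flat,G_z^\flat)|&\ls\|F\|_{L^q}\,|y|^{-1+1/q}\big(\log(2+|y|^{-1})\big)^{2/q},\\
|Q_z(G_z^\flat,G_z^\sharp)|&\ls\|F\|_\infty\log(2+|y|^{-1}).
\end{align*}
Both norms of $F$ are at most $\|F\|_{q,1}$. So \eqref{HS} gives
\begin{equation}\label{ellbound}
|\ell_R(F)|\ls\|F\|_{q,1}\quad(q<\infty),\qquad|\ell_R(F)|\ls\|F\|_\infty\log R.
\end{equation}
For $F=\cc_1$ this is the required bound.

\medskip
\noindent\textbf{4. Estimate of $\ell_R(\cc_0)$.}
By \eqref{ell}, $\ell_R$ is integration against an even $L^1$ kernel. We compute its Fourier transform. Write $k[X,Z]=(k(X)-k(Z))/(X-Z)$ and $k_1(\tau)=\tau k(\tau)$. For constant $F$, the Helffer-Sj\"ostrand formula and partial fractions give
\[
\ell_R(e^{ix\cdot\eta}F)=\int\Big(k\big[|\xi|^2,|\xi+\eta|^2\big]F_a\xi\cdot(\xi+\eta)-k_1\big[|\xi|^2,|\xi+\eta|^2\big]F_m\Big)\frac{d\xi}{(2\pi)^n}.
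\]
The frequency cutoffs have disappeared because the divided differences vanish when $|\xi|,|\xi+\eta|\ge2$. Now
\[
k\big[|\xi|^2,|\xi+\eta|^2\big]=\int_0^1k'\big(|\xi+s\eta|^2+u\big)ds,\qquad u=s(1-s)|\eta|^2,
\]
and similarly for $k_1$. We translate $\xi$ by $s\eta$. This leaves integrals $\int k'(|\xi|^2+u)P(\xi)\,d\xi$, and the same with $k_1$, where $P$ is a monomial. Their coefficients are polynomials in $s$ and $\eta$.

If $|\eta|\le1$, then $0\le u\le1/4$. In this range the integrals are smooth in $u$, uniformly in $R$. This is clear for the part $\theta_1$ of $k$. For the part $\theta h_R$, polar coordinates give integrals of the form
\[
\int(\theta h_R)'(\tau)(\tau-u)^{j/2}\,d\tau,
\]
and likewise for $k_1$. Here $\tau-u\ge1/4$, so all derivatives can be put on the last factor.

Since $\hat\cc_0$ is supported in $\{|\eta|\le1/2\}$, it follows that $\ell_R(\cc_0)$ is the integral of $\cc_0$ against an even kernel which is bounded in $\mathcal S(\R^n)$, uniformly in $R$. The linear Taylor term of $\cc_0$ at the origin integrates to zero, and $\cc_0(0)=-\cc_1(0)$. Hence
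\[
|\ell_R(\cc_0)|\ls|\cc_0(0)|+\|\nabla^2\cc_0\|_\infty\ls E.
\]
This completes the proof.

\section{Proof of Theorem \ref{T4}}

\noindent\textbf{1. A single scale.}
For $K\ge4$, let $0\le\psi_K\le1$ be smooth, supported in $[1,K+1]$ and equal to one on $[2,K]$, with derivatives bounded uniformly in $K$. For small $\kappa>0$, put
\[
f_{\kappa,K}(x)=\kappa\,\psi_K(|x|)\cos(2|x|+\phi_n),\qquad F=\big((\tfrac n2-1)f_{\kappa,K}I,\ \tfrac n2f_{\kappa,K}\big).
\]
Thus $F$ is the linear part of $\cc$ for the metric $(1+f_{\kappa,K})|dx|^2$. We claim that, for a suitable phase $\phi_n$, there is $b_n>0$ such that
\begin{equation}\label{lower}
\ell_R(F)=b_n\kappa\log K+O(\kappa),\qquad K\le R.
\end{equation}

The functional \eqref{ell} is linear in $k$. The part $\theta_1$ contributes $O(\kappa)$, by the proof of \eqref{ellbound}, since $w\approx1$ on its support. As $F$ vanishes near the origin, we may restore the holomorphic term $Q_z(G_z^\sharp,G_z^\sharp)$ in \eqref{ell}. By Green's formula, the part $\theta h_R$ then contributes
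\begin{equation}\label{stone}
\frac1\pi\im\int\theta(\tau)h_R(\tau)\,Q_\tau(G_{\tau+i0},G_{\tau+i0})\,d\tau.
\end{equation}
For $\tau=s^2\in[1/2,3/2]$ and $|x|\ge1$, the asymptotics of the Hankel functions give
\[
G_{\tau+i0}(x)=|x|^{-\frac{n-1}2}e^{is|x|}\big(C_ns^{\frac{n-3}2}+O(|x|^{-1})\big),\qquad C_n\ne0.
\]
The radial derivative has the same form with $isC_n$ in place of $C_n$, and the error terms may be differentiated in $s$. Hence
\[
Q_\tau(G_{\tau+i0},G_{\tau+i0})=\int f_{\kappa,K}(x)\,|x|^{1-n}e^{2is|x|}\big((n-1)C_n^2s^{n-1}+O(|x|^{-1})\big)dx.
\]
This is $O(\kappa K)$. So replacing $h_R$ in \eqref{stone} by the indicator function of $(-\infty,1]$ costs $O(\kappa K/R)=O(\kappa)$. We then integrate by parts in $s$. The boundary term at $s=1$ shows that
\[
\ell_R(F)=\int f_{\kappa,K}(x)\Big(b_n'\,|x|^{-n}\cos(2|x|+\phi_n)+O(|x|^{-n-1})\Big)dx+O(\kappa),
\]
where $b_n'>0$ and $\phi_n$ are determined by $C_n$. We use this $\phi_n$ in the definition of $f_{\kappa,K}$, and \eqref{lower} follows.

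\medskip
\noindent\textbf{2. Superposition.}
On the flat torus, consider
\[
g=\Big(1+\sum_{l\ge1}f_{\kappa_l,K_l}(\la_lx)\Big)|dx|^2,
\]
where $\la_0$ is large, $\kappa_1$ is small, and
\begin{equation}\label{sparse}
4\le K_l\le\kappa_l^{-1/(8n)},\qquad\frac{K_l+1}{\la_l}\le\frac1{2\la_{l-1}},\qquad\kappa_{l+1}\le\kappa_l^2.
\end{equation}
The summands are supported in disjoint annuli which shrink to the origin.

Fix $l$, and write $\la,\kappa,K$ for $\la_l,\kappa_l,K_l$. We discard the summands of index less than $l$ and dilate by $\la$. This gives a model of radius $d=1/\la_{l-1}$, in which $\cc=F+O(\kappa^2)$ is supported in $\{|x|\le K+1\}$. Thus \eqref{hyp} holds with
\[
q=4,\qquad\cc_0=0,\qquad E\ls\kappa K^{n/4}\le\kappa^{31/32},
\]
and $\alpha(R)=ER^{3/4}$. Take $R_0\approx\kappa^{-1}$ and $R_1\approx\kappa^{-1/8}$. Then \eqref{small} holds, and both $ER_1^{-1/4}$ and $R_1^6E^2$ are $O(\kappa)$. So \eqref{master}, \eqref{ellbound} and \eqref{lower} give
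\begin{equation}\label{example}
\la_l^{-n}\RR(0,\la_l)\ge b_n\kappa_l\log K_l-C\kappa_l-C\la_{l-1}/\la_l,
\end{equation}
with $C$ depending only on $n$.

For (a), take $\kappa_l=\kappa(\la_l)$ and $K_l=\kappa_l^{-1/(8n)}$. By concavity $\omega(t)\gtrsim t$ for small $t$. Hence $\kappa(\la)\gtrsim\la^{-2}$, and $\la\kappa(\la)\log(1/\kappa(\la))$ is unbounded for both values of $j$. So we can choose $\la_l$ inductively such that \eqref{sparse} holds and
\[
\la_l\kappa_l\log(1/\kappa_l)\ge l\la_{l-1}.
\]
Then \eqref{example} gives the required lower bound. The derivatives of order $j$ and $j+1$ of the $l$-th summand are $O(\omega(1/\la_l))$ and $O(\la_l\omega(1/\la_l))$, respectively. Since $\omega$ is concave, the summands are uniformly bounded in $C^{j,\omega}$. Their supports are disjoint, so $g\in C^{j,\omega}$.

For (b), take $\kappa_l=2^{-l}\la_l^{n/p-2}$, and let $K_l=K$ be a constant with $b_n\log K\ge2C+1$. The $l$-th summand has $W^{2,p}$ norm $O(2^{-l})$, so $g\in W^{2,p}$. Since $n/2<p<n$, we can choose $\la_l$ such that \eqref{sparse} holds, $\kappa_l\la_l\ge\la_{l-1}$ and $\log\la_l\ge2^l$. Then \eqref{example} gives
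\[
\RR(0,\la_l)\ge\la_l^{n-2+n/p}/\log\la_l,
\]
which proves (b).

\section{Appendix: Proof of Lemmas \ref{local} and \ref{ground}}

\begin{proof}[Proof of Lemma \ref{local}]
Let $F$ be an even function with $F(s)=O(\jp s^{-n-2})$ and $\operatorname{supp}\hat F\subset[-d/4,d/4]$. By finite propagation speed and the continuity of the kernels,
\begin{equation}\label{same}
\rho(x_0)\sum_jF(\la_j)|e_j(x_0)|^2=\la^n\int F(\la\sqrt\tau)\,d\mu(\tau).
\end{equation}
Fix an even Schwartz function $\phi\ge0$ with integral one and Fourier support in $[-1/4,1/4]$. Let $F_1$ and $F_2$ be the convolutions of $d\,\phi(d\,\cdot)$ with $\mathbf 1_{[-\la,\la]}$ and with $\jp{d(|s|-\la)}^{-n-2}$, respectively. Then $F_2(s)\approx\jp{d(|s|-\la)}^{-n-2}$, and
\[
|\mathbf 1_{[-\la,\la]}-F_1|+\mathbf 1_{[\la,\la+1/d]}\ls F_2.
\]
We apply \eqref{same} to $F_1$ and $F_2$. It follows that the left side in the lemma is at most a constant times
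\[
\la^n\int\jp{d\la(\sqrt\tau-1)}^{-n-2}d\mu(\tau).
\]
For $0<s\le1$, the definition of $\Lambda$ gives $\mu([1-s,1+s])\ls\Lambda(R_0)(s+R_0^{-1})$. This bounds the part $\tau\le2$ of the integral as required, and \eqref{rough} bounds the rest by $O((d\la)^{-1})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ground}]
We use standard elliptic theory, for which see \cite{GT}. The potential belongs to $L^{p_1}$ for some $p_1>n/2$. So $H_V$ is defined by its quadratic form on $H^1$, and its lowest eigenvalue $E_0$ has a H\"older continuous, strictly positive eigenfunction $\phi$.

Let $a$ and $m$ be the coefficients of $-\Delta_g$ in a chart. Since $1/(2p)>1/p-1/n$, the Sobolev embedding gives $\nabla a\in L^{2p}$ and $V\phi\in W^{-1,2p}$. As $a$ is continuous, the estimates for equations in divergence form give $\nabla\phi\in L^{2p}$. Thus
\[
a^{ij}\partial_i\partial_j\phi=m(V-E_0)\phi-\partial_ia^{ij}\,\partial_j\phi\in L^{p,\infty}.
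\]
The Calder\'on-Zygmund estimates and real interpolation give $\nabla^2\phi\in L^{p,\infty}$. The same then holds for $\rho=\phi^2$.

Since $2p>n$, multiplication by $\phi$ is an isomorphism of $H^1$. The equation for $\phi$ gives
\[
\int\big(|\nabla(\phi u)|_g^2+(V-E_0)|\phi u|^2\big)dv_g=\int|\nabla u|_g^2\,\rho\,dv_g.
\]
So the functions $\phi e_j$ form an orthonormal basis of eigenfunctions of $H_V$, with eigenvalues $\la_j^2+E_0$. This proves the lemma.
\end{proof}

\end{document}
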